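\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{thmH}{Theorem H}
\newtheorem*{thmCY}{Theorem C-Y}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\KL}{\operatorname{KL}}

\begin{document}

\title{\bf Host's Theorem at the Borel--Cantelli threshold}
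\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ and $q$ be multiplicatively independent integers and let $\mu$ be an ergodic $\times p$-invariant measure of positive entropy. By Host's Theorem, the sequence $q^nx$ is uniformly distributed modulo one for $\mu$-almost all $x$. We show that this sequence also hits shrinking targets at the rate predicted by the second Borel--Cantelli Lemma. That is, if $\psi$ is decreasing and $\sum\psi(n)=\infty$, then for any points $y_n$ the inequality $\|q^nx-y_n\|<\psi(n)$ has infinitely many solutions for $\mu$-almost all $x$. We also show that for $\mu$-almost all $x$ the arcs of radius $C(x)/n$ centred at $q^nx$ cover the whole circle infinitely often. No self-similarity, mixing or Fourier decay is assumed. The role usually played by quasi-independence on average is taken by an entropy inequality.
\end{abstract}

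{\footnotesize
\noindent\emph{Key words and phrases}: $\limsup$ sets, Borel--Cantelli Lemma, Host's Theorem, entropy, Dvoretzky covering.

\noindent\emph{Mathematics Subject Classification 2020}: Primary 11J83; Secondary 11K16, 37A44, 60F20.}

\section{Introduction}

A divergence theorem in metric number theory asserts that a $\limsup$ set has full measure as soon as a natural series diverges. Most theorems of this kind are proved by estimating the measures of the underlying sets and of their pairwise intersections. For a singular measure such estimates come from special structure, typically Fourier decay or self-similarity. In the rigidity theory of the maps $\times p$ and $\times q$, on the other hand, positive entropy is known to be enough to force Lebesgue-like behaviour at a qualitative level \cite{Rudolph,Host}. The aim of this paper is to show that positive entropy is also enough for an exact divergence theorem.

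\subsection{Background and Motivation}

Let $\T:=\R/\Z$, let $\|\cdot\|$ be the distance to the nearest integer and let $|\cdot|$ denote Lebesgue measure. Given an integer $q\ge2$, a function $\psi:\N\to[0,\infty)$ and a sequence $\mathbf y=(y_n)$ in $\T$, consider
$$
W_q(\psi,\mathbf y):=\limsup_{n\to\infty}E_n\,,\qquad E_n:=\{x\in\T:\|q^nx-y_n\|<\psi(n)\}\,.
$$
Let $\mu$ be a probability measure on $\T$. The divergence Borel--Cantelli Lemma gives $\mu(W_q(\psi,\mathbf y))>0$ if $\sum\mu(E_n)=\infty$ and the sets are \emph{quasi-independent on average}, meaning that
\begin{equation}\label{qia}
\sum_{m,n\le Q}\mu(E_m\cap E_n)\le C\Big(\sum_{n\le Q}\mu(E_n)\Big)^2\qquad\text{for infinitely many }Q .
\end{equation}
Beresnevich $\&$ Velani \cite{BV} proved a converse: for a doubling measure, full measure is always witnessed by suitably trimmed sets which satisfy a local form of \eqref{qia}. Their trimming is extracted from the full measure statement itself. So the problem remains of how to prove such a statement when $\mu(E_n)$ and $\mu(E_m\cap E_n)$ cannot be estimated.

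For Lebesgue measure there is no difficulty, and $W_q(\psi,\mathbf y)$ is null or full according as $\sum\psi(n)$ converges or diverges \cite{Philipp}. Analogous results hold for measures with sufficient Fourier decay \cite{PVZZ}. Our concern is with measures invariant under $T:x\mapsto px \bmod 1$. Apart from Lebesgue measure, these have no Fourier decay. The basic result about them is due to Host \cite{Host} for coprime $p,q$ and to Hochman $\&$ Shmerkin \cite{HS} in general; see also \cite{Hochman22}. It contains Rudolph's measure rigidity theorem \cite{Rudolph}.

\begin{thmH}
Let $p,q\ge2$ be multiplicatively independent and let $\mu$ be an ergodic $T$-invariant probability measure of positive entropy. Then $(q^nx)_{n\in\N}$ is uniformly distributed in $\T$ for $\mu$-almost all $x$.
\end{thmH}

Theorem~H deals with targets of fixed size. Velani conjectured that for the natural measure on the middle-third Cantor set, with $q=2$ and $\mathbf y=\mathbf 0$, shrinking targets obey the same law as for Lebesgue measure; see \cite{ACY}. Baker \cite{Baker} extended the conjecture to arbitrary $\psi$ and $\mathbf y$. After partial results in \cite{ACY,Baker,ABCY,DLWW,Bandi}, Velani's conjecture was recently proved by Chow $\&$ Yu \cite{CY}. In dimension one their result reads as follows.

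\begin{thmCY}
Let $\mu$ be a missing-digit measure in a prime base $p\ge3$, let $p\nmid q$ and let $\psi$ be non-increasing. Then $\mu(W_q(\psi,\mathbf 0))$ is $0$ if $\sum\psi(n)<\infty$ and $1$ otherwise.
\end{thmCY}

The digits of a missing-digit measure are independent. This gives a product formula for its Fourier transform, which Chow $\&$ Yu use to verify \eqref{qia}. A measure as in Theorem~H need not even be weakly mixing, and no such formula exists. We show that the divergence statement nevertheless holds in the full generality of Theorem~H.

\subsection{Statement of results}

Throughout, $p,q\ge2$ are multiplicatively independent integers and $\mu$ is an ergodic $T$-invariant Borel probability measure on $\T$ with entropy $h>0$. The word `digit' refers to base $p$ unless stated otherwise.

\begin{theorem}\label{main}
Let $\psi:\N\to[0,\infty)$ either be non-increasing or satisfy $\psi(n)=O(n^{-\kappa})$ for some $\kappa>0$. Then
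$$
\mu\big(W_q(\psi,\mathbf y)\big)=1\qquad\text{for every sequence }\mathbf y
$$
if and only if
$$
\sum_{n=1}^\infty\psi(n)=\infty\,.
$$
Moreover, if the sum diverges then full measure persists when each $y_n=y_n(x)$ is allowed to be a function of the first $\sqrt n$ digits of $x$.
\end{theorem}

\begin{rem}
Chow $\&$ Yu ask whether the primality of the base and the monotonicity of $\psi$ are needed in Theorem~C-Y. On the divergence side, Theorem~\ref{main} removes the first assumption, and removes the second for every $\psi$ with some power decay.
\end{rem}

\begin{rem}
The substance of Theorem~\ref{main} is the `if' part. When the sum converges, Fubini's theorem gives $\mu(W_q(\psi,\mathbf y))=0$ for Lebesgue almost every constant sequence $\mathbf y$, and this is the `only if' part. We do not prove that convergence implies zero measure for a \emph{prescribed} $\mathbf y$.
\end{rem}

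The exceptional set in Theorem~\ref{main} depends on the target. The next result treats all targets simultaneously, as in Dvoretzky's covering problem.

\begin{theorem}\label{cover}
For $\mu$-almost all $x$,
$$
\sup_{y\in\T}\ \liminf_{n\to\infty}\ n\,\|q^nx-y\|<\infty\,.
$$
\end{theorem}

\begin{rem}
Hauke, Shubin, Stefanescu $\&$ Zafeiropoulos \cite{HSSZ} proved this for measures with polynomial Fourier decay, and for all lacunary sequences. They also showed that for Lebesgue measure the supremum is almost surely positive. Hence the factor $n$ in Theorem~\ref{cover} cannot be replaced by one of faster growth.
\end{rem}

Both theorems will be deduced from an inequality which concerns a single scale $n\approx N$. Stating it requires some notation. We regard $x=0.x_1x_2\ldots$ as a random variable with law $\mu$. We write $x_E$ for its digits with positions in $E$, and $x^{(t)}:=0.x_1\ldots x_t$. Shannon entropy and mutual information are denoted by $H$ and $I$. Recall that
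$$
h_t:=H(x_{t+1}\mid x_{[1,t]})\quad\text{decreases to }h\,.
$$
Let $\theta:=\log q/\log p$. Among the primes dividing $p$, fix a prime $\ell$ whose valuation $v=v_\ell$ minimises $\theta_0:=v(q)/v(p)$. Then $q\ge p^{\theta_0}$, and equality is excluded by multiplicative independence. So we may fix $a,b$ with
$$
\theta_0<a<b<\theta\,.
$$
Fix $\kappa\in(0,1]$. For $\ve>0$ and a large integer $N$, put
$$
L:=\lfloor\ve N\rfloor,\qquad M:=\lfloor\theta N\rfloor,\qquad D:=\lfloor(\theta-b)N/2\rfloor,\qquad \delta_N:=h_D-h_{2M},
$$
$$
u:=\lfloor\kappa\log_pN\rfloor,\qquad s:=\Big\lfloor\frac{hu}{10\log p}\Big\rfloor,\qquad P:=p^s .
$$
Thus $s\asymp\log N$, $P\le N^{1/10}$ and $P^5\le e^{hu/2}$.

An \emph{array} is a family of arcs $I_{k,i}\subset\T$, indexed by integers $0\le k,i<L$, each of which is empty or has length in $[N^{-2},N^{-\kappa}]$. We call $k$ the \emph{row} of $(k,i)$. The \emph{weight} $\omega(S)$ of a set $S$ of indices is $\sum_{(k,i)\in S}|I_{k,i}|$. To \emph{restrict} an array to a set of indices is to make all the other arcs empty. We cut the index set into \emph{strips} in two ways:
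$$
S_j:=\{(k,i):js\le k+\theta i<(j+1)s\},\qquad S'_g:=\{(k,i):gs\le v(p^kq^i)<(g+1)s\}.
$$
An array is \emph{$(K,\gamma)$-balanced} if its total weight is at least $\gamma KL$ and every strip of either kind has weight at most $Ks$.

\begin{proposition}\label{key}
For every $\gamma\in(0,1)$ there exist $0<\ve<\frac12\min\{1,a\}$ and $\tau,c>0$ such that the following holds for all sufficiently large $N$ and all $K\in[(\log N)^{-2},1]$.

Let an array $(I_{k,i})$ and a family $\fF$ of at most $e^{\tau L}$ sets of rows be given as functions of $x_{[1,aN]}$. Let $\cK$ be a set of rows depending measurably on $x$, and let
$$
\cK^*:=\{k\in\cK:\ p^kq^{N+i}x\notin I_{k,i}\ \text{ for all }0\le i<L\}.
$$
Suppose that, with probability at least $\gamma$, the set $\cK^*$ belongs to $\fF$ and the restriction of the array to the rows in $\cK^*$ is $(K,\gamma)$-balanced. Then
\begin{equation}\label{keyineq}
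\E\,\#(\cK\setminus\cK^*)\ +\ H\big(\cK\mid x_{[1,aN]}\big)\ +\ L\,\delta_N\ \ge\ c\,KL\,.
\end{equation}
\end{proposition}

\begin{rem}
The quantity $\delta_N$ measures how much the digits at distance about $N$ help to predict the next digit. Inequality \eqref{keyineq} says that missing targets of total length $K$ at scale $N$ forces $\delta_N\gg K$. Along well separated scales the $\delta_N$ have sum at most $\log p$, so a divergent series of targets cannot be missed. The bound is linear in $K$, which is why no extra divergence is needed. The telescoping is in the spirit of Tao's entropy decrement argument \cite{Tao16}.
\end{rem}

\section{Proof of results}

Unless indicated otherwise, implied constants depend at most on $p,q,h$ and $\kappa$. The meaning of `large $N$' and the $o(\cdot)$ terms may depend on $\mu$ and on all fixed parameters, but not on $K$, the array, $\fF$ or $\cK$.

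\subsection{Preliminaries}

We use three standard facts about entropy. First, let $E\subset[1,2M]$ be a union of boundedly many intervals. Subadditivity, applied to $E$ and to its complement, gives $H(x_E)=h\,\#E+o(N)$. Hence for disjoint sets $E,E'$ of this kind
\begin{equation}\label{nearind}
I(x_E;x_{E'})=o(N)\,.
\end{equation}
Secondly, let $\pi$ and $\sigma$ be probability measures on a finite set, with relative entropy $\KL(\pi\|\sigma)$. By Jensen's inequality,
\begin{equation}\label{gibbs}
\int\log G\,d\pi\le\KL(\pi\|\sigma)\qquad\text{whenever }G>0\text{ and }\int G\,d\sigma=1\,.
\end{equation}
Thirdly, suppose that $Q$ takes values in a set of size $n$, and that $\cZ$ is a subset of size at most $e^{-t}n$ determined by a random variable $\cY$. Then
\begin{equation}\label{fano}
H(Q\mid\cY)\le\log2+\log n-t\,\Prob(Q\in\cZ)\,.
\end{equation}

The next three lemmas are arithmetic. The first follows Mahler's argument for the powers of $3/2$ \cite{Mahler}.

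\begin{lemma}\label{ridout}
Uniformly for integers $t\in[aN,bN]$ and $1\le W<2^{(a-\theta_0)N}$, we have
$$\|Wq^Np^{-t}\|\ge W^{-1}e^{-o(N)}.$$
\end{lemma}

\begin{proof}
Let $X^*$ denote the largest divisor of $X$ coprime to $pq$. Ridout's theorem \cite{Ridout} (see also \cite[\S6.2]{BG}) gives, for each $\eta>0$, a constant $c_\eta>0$ such that
$$
|X-Y|\,X^*Y^*\ge c_\eta Y^{1-\eta}
$$
for all distinct coprime $X,Y\in\N$ with $\frac12\le X/Y\le2$. On dividing by the greatest common divisor, we see that coprimality may be dropped. Take $X=Wq^N$ and $Y=Ap^t$, where $A\ge1$ is an integer nearest to $Xp^{-t}$. The bound on $W$ gives $v(X)<t\,v(p)$, so $X\ne Y$. Since $X^*\le W$ and $Y^*\le A$, we get $|X-Y|p^{-t}\ge c_\eta W^{-1}Y^{-\eta}$. Finally, $\log Y=O(N)$.
\end{proof}

Quasi-independence on average enters only through the following statement about Lebesgue measure.

\begin{lemma}\label{overlap}
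Let $J_{k,i}$ be finitely many arcs, indexed by distinct pairs of non-negative integers, of total length $\omega\le1$. Then the set of $z\in\T$ with $p^kq^iz\in J_{k,i}$ for some $(k,i)$ has measure $\gg\omega$.
\end{lemma}

\begin{proof}
Take two of the arcs, $J$ and $J'$, and write $p^{k-k'}q^{i-i'}=\alpha/\beta$ in lowest terms. The corresponding intersection has measure $|\{z:\alpha z\in J,\ \beta z\in J'\}|$. Given $\beta z$, the point $\alpha z$ is uniform on a coset of $\beta^{-1}\Z/\Z$. By this and symmetry, the measure is at most
$$
|J||J'|+\frac{|J|+|J'|}{\max\{\alpha,\beta\}}\,.
$$
Multiplicative independence gives $\log\max\{\alpha,\beta\}\gg|k-k'|+|i-i'|$. So the sum over all pairs is $\ll\omega$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{cong}
For all $A\ge1$ and $\eta>0$ there is $B$ with the following property. Let $N$ be large and let $W\ge B\log N$, $v_0\ge0$ and $\xi$ be integers. Then the congruence
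$$
t\,p^kq^i\ell^{-v_0}\equiv\xi\pmod{\ell^W}
$$
has at most $N^\eta$ solutions with $0<|t|\le N^A$, $\,0\le k,i<N$ and $0\le v(p^kq^i)-v_0\le A\log N$.
\end{lemma}

\begin{proof}
The left hand side has valuation at most $3A\log N\le W/2$, so this valuation is the same for all solutions. At the cost of a factor $O(A\log N)$ we fix $v(t)$, and hence also $v(p^kq^i)$. Writing $n'$ for the $\ell$-free part of $n$, we obtain
\begin{equation}\label{unitcong}
t'(p')^k(q')^i\equiv\xi'\pmod{\ell^{\lceil W/2\rceil}}\,.
\end{equation}
The $\ell$-adic units in the group generated by $p$ and $q$ form an infinite cyclic group, with generator $\rho$ say. Two solutions with the same $t'$ give $\rho^n\equiv1$ modulo $\ell^{\lceil W/2\rceil}$ with $|n|\le N$. For $n\ne0$ we have $v(\rho^n-1)\le v(n)+O(1)$. Thus, for large $B$, a solution is determined by $t'$.

Fix an integer $r>3/\eta$ and multiply together $r$ instances of \eqref{unitcong}. If $\ell^{W/2}>2N^{Ar}$, then the integer $t_1'\cdots t_r'$ is determined by $\sum k_j$ and $\sum i_j$. It therefore takes at most $(rN)^2$ values. By the divisor bound each value arises from $N^{o(1)}$ tuples. So there are at most $N^{2/r+o(1)}$ solutions.
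\end{proof}

\subsection{The entropy of $q^Nx$}

Lindenstrauss, Meiri $\&$ Peres \cite{LMP} showed that high convolution powers of $\mu$ have nearly full entropy. We need a version for summands which are only approximately independent. The use of the Berry--Esseen inequality in this context is due to Hochman \cite{Hochman14}.

\begin{lemma}\label{sums}
For every $\eta>0$ there are an even integer $R$ and $\tau_0>0$ such that the following holds for large $m$. Let $X^1,\dots,X^R$ each be distributed as $\lfloor p^mx\rfloor$, and suppose that
$$
\sum_jH(X^j)-H(X^1,\dots,X^R)\le\tau_0m\,.
$$
Then for any choice of signs, $W:=\sum_j\pm X^j$ satisfies $H(W)\ge(1-\eta)m\log p$.
\end{lemma}

\begin{proof}
We will choose in turn $\eta_1$ small, $r$ large, $R$ large, $d$ large and $\tau_0$ small. Write $p^{-m}X^j=0.x^j_1\ldots x^j_m$. Let $\cF_t$ consist of the first $t$ digits of all the $X^j$. For $t\le m-d$ put
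$$
B^j_t:=0.x^j_{t+1}\ldots x^j_{t+d}\,,\qquad Q_t:=\lfloor p^{t-m-r}W\rfloor\,.
$$
Since $Q_{t-1}=\lfloor Q_t/p\rfloor$,
\begin{equation}\label{chain}
H(W)\ge\sum_{t=1}^{m-d}H(Q_t\mid Q_{t-1},\cF_t)\,.
\end{equation}
There is an integer $A_t$, determined by $\cF_t$, such that $p^{t-m}W$ differs from $\Sigma_t:=A_t+\sum_j\pm B^j_t$ by at most $Rp^{-d}\le1$.

Let $\pi_t$ be the law of $(B^j_t)_j$ given $\cF_t$. Let $\pi^j_t$ be the law of $B^j_t$ given $x^j_{[1,t]}$, and let $\pi'_t:=\prod_j\pi_t^j$. If $C_t:=\sum_jH(x^j_{[1,t]})-H(\cF_t)$, then $C_t$ is non-decreasing and $\E\KL(\pi_t\|\pi'_t)=C_{t+d}-C_t$. The sum of these terms is at most $d\tau_0m$. By Pinsker's inequality, if $\tau_0$ is small then the expected total variation distance between $\pi_t$ and $\pi_t'$ is at most $\eta_1$ on average over $t$.

Extend the digits of $x$ to a two-sided stationary sequence, and let $V$ be the variance of $0.x_1x_2\ldots$ given $(x_n)_{n\le0}$. On the event $V=0$ the past determines the future, and this remains so after a shift. By ergodicity this event has probability $0$ or $1$, and $h>0$ rules out $1$. Choose $\beta>0$ with $\Prob(V\le2\beta)<\eta_1$. By martingale convergence, for large $d$ and $t$ the variance of $\pi^j_t$ exceeds $\beta$ with probability at least $1-2\eta_1$. So with probability at least $1-4\eta_1$ this happens for at least half of the $j$. In that case the variance $\sigma^2$ of $\Sigma_t$ under $\pi'_t$ is at least $R\beta/2$.

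By the Berry--Esseen inequality, the $\pi'_t$-probability that $\Sigma_t$ lies in a given interval is within $O(1/\sigma)$ of its Gaussian value. We use this within distance $p^{r/3}\sigma$ of the mean, and Chebyshev's inequality beyond it. It follows that under $\pi_t'$ both of the quantities
$$
\Prob\big(\operatorname{dist}(\Sigma_t,p^r\Z)\le1\big),\qquad
\sum_{n\in\Z}\big|\Prob(\lfloor p^{-r}\Sigma_t\rfloor=n)-\Prob(\lfloor p^{-r}\Sigma_t\rfloor=n+1)\big|
$$
are $O(p^{-2r/3}+p^r/\sigma)$. This is at most $\eta_1$ for suitable $r$ and $R$.

Consequently, on average over $t$ and $\cF_t$, the law of $Q_t$ given $\cF_t$ is within $O(\eta_1)$ of its translate by $1$ in total variation. It is then within $O(\eta_1)$ of a law which is uniform on each block $\{pn,\dots,pn+p-1\}$. Hence the average term in \eqref{chain} is at least $(1-\eta/2)\log p$ if $\eta_1$ is small.
\end{proof}

From now on, let
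$$
z:=q^Nx^{(2M)}\bmod1\qquad\text{and}\qquad\cY:=x_{[1,2M]\setminus(aN,bN]}\,.
$$
The next lemma says that the digits in $(aN,bN]$ alone spread $z$ out down to an exponentially small scale. Its proof adapts the entropy increment argument of Kaimanovich $\&$ Vershik \cite{KV}, using conditionally independent trials as in \cite{Tao10}.

\begin{lemma}\label{full}
For every $\eta>0$ there is $\ve_0>0$ such that if $0<\ve'\le\ve_0$ and $m=m(N)\sim\ve'N$, then for large $N$
$$
H\big(\lfloor p^mz\rfloor\mid\cY\big)\ge(1-\eta)\,m\log p\,.
$$
\end{lemma}

\begin{proof}
Let $R=2r$ and $\tau_0$ be given by Lemma~\ref{sums} for $\eta/4$. Choose $n:=\lfloor(b-a)/(2\ve')\rfloor$ disjoint blocks $(t_j-m,t_j]$ inside $(aN,bN]$, and let $X_j$ be the integer formed by the digits of $x$ in the $j$th block. This block contributes $\alpha_jX_j$ to $z$, where $\alpha_j:=q^Np^{-t_j}$. Working in $\Z/p^m\Z$, put $Y_j:=\lfloor p^m\alpha_jX_j\rfloor$. All entropies in this group are at most $m\log p$, so there is $0\le i<n$ for which
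$$
S:=Y_1+\dots+Y_i\quad\text{and}\quad U:=S+Y_{i+1}\qquad\text{satisfy}\qquad H(U)-H(S)\le\frac{m\log p}n\,.
$$
Write $X:=X_{i+1}$, $\alpha:=\alpha_{i+1}$ and $Y_{i+1}=Y(X)$. We have $I(X;S)=o(N)$ by \eqref{nearind}, and $I(X;U)=H(U)-H(S)+I(X;S)$. So if $\ve_0$ is small enough, $\Delta:=I(X;S)+I(X;U)$ satisfies
$$
r\Delta\le\min\{\tau_0,\eta/8\}\,m\,.
$$

We now build a Markov chain, starting from a copy $S^0$ of $S$. Given $S^{j-1}$, draw $X^j$ from the law of $X$ conditioned on $S=S^{j-1}$, and put $U^j:=S^{j-1}+Y(X^j)$. Then draw $\tilde X^j$ from the law of $X$ conditioned on $U=U^j$, and put $S^j:=U^j-Y(\tilde X^j)$. Each $S^j$ is distributed as $S$, and each entry of $\mathbf X:=(X^1,\tilde X^1,\dots,X^r,\tilde X^r)$ is distributed as $X$. By the chain rule,
$$
H(\mathbf X\mid S^0)=rH(X\mid S)+rH(X\mid U)=RH(X)-r\Delta\,.
$$
Hence $I(\mathbf X;S^0)\le r\Delta$, and Lemma~\ref{sums} applies to $W:=\sum_j(X^j-\tilde X^j)$.

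Modulo $p^m$, the difference $S^r-S^0$ is a function of $\mathbf X$ lying within $r$ of $p^m\alpha W$. Also $|W|<rp^m$. If $\ve_0$ is small, then by Lemma~\ref{ridout} the points $\alpha W\bmod1$ for distinct values of $W$ are $p^{-m}e^{-o(N)}$ apart. Thus $S^r-S^0$ determines $W$ up to $e^{o(N)}$ possibilities, and
$$
H(S)=H(S^r)\ge H(S^r-S^0\mid S^0)\ge H(W)-r\Delta-o(N)\ge(1-\eta/2)\,m\log p\,.
$$
Finally, let $\cY'$ consist of the digits in $[1,2M]$ outside the first $i$ blocks. It includes $\cY$, and together with $\lfloor p^mz\rfloor$ it determines $S$ up to $O(n)$ possibilities. By \eqref{nearind},
$$
H(\lfloor p^mz\rfloor\mid\cY)\ge H(S\mid\cY')-o(N)\ge H(S)-o(N)\,.\qedhere
$$
\end{proof}

\subsection{A large deviation estimate for Lebesgue measure}

By Lemma~\ref{full} and \eqref{fano}, the point $z$ rarely lies in a set of exponentially small Lebesgue measure. We now construct the set to which this will be applied.

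For an arc $I$ with centre $c_I$, let $\chi_I(\zeta):=\max\{0,1-4\|\zeta-c_I\|/|I|\}$, and let $\chi_\varnothing:=0$. Call $C_{j,g}:=S_j\cap S_g'$ a \emph{cell}. Since $\theta\ne\theta_0$, every cell has diameter $O(s)$. There are $O(L/s)$ non-empty strips of each kind.

Suppose we are given an array, real numbers $\lambda_{k,i}$ and probability measures $\sigma_j$ on $[0,1)$. For $\zeta\in\T$ define
$$
\phi_{j,g}(\zeta,y):=\max_{(k,i)\in C_{j,g}}\chi_{I_{k,i}}(p^kq^i\zeta+\lambda_{k,i}y),\qquad
\Psi(\zeta):=-\sum_j\log\int\prod_g\big(1-\tfrac12\phi_{j,g}(\zeta,y)\big)\,d\sigma_j(y),
$$
where an empty maximum is $0$.

\begin{lemma}\label{ldp}
There is $c_1=c_1(p,q,h,\kappa)>0$ such that the following holds for all $\gamma,\ve\in(0,1)$, large $N$ and $K\in[(\log N)^{-2},1]$. Suppose that the array is $(K,\gamma)$-balanced, and that whenever $(k,i)\in S_j$ and $I_{k,i}\neq\varnothing$ we have
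\begin{equation}\label{spread}
\sigma_j\{y:\lambda_{k,i}y\in I\}\le P^{-3}\qquad\text{for every arc $I$ with }|I|\le N^{-\kappa}.
\end{equation}
Then
$$
\big|\{\zeta\in\T:\Psi(\zeta)<c_1\gamma KL\}\big|\le e^{-c_1\gamma L}.
$$
\end{lemma}

\begin{proof}
Let $\zeta$ be uniform on $\T$, and let $\Lambda$ be a large integer depending only on $p,q,h,\kappa$. Choose a residue class $\cG$ modulo $\Lambda$ with $\sum_{g\in\cG}\omega(S'_g)\ge\gamma KL/\Lambda$. Every cell has weight $O(s^2N^{-\kappa})\le1$, and $\chi_I\ge\frac12$ on a quarter of $I$. So Lemma~\ref{overlap} gives a constant $c_0\in(0,1]$ such that
\begin{equation}\label{cellmean}
c_0\,\omega(C_{j,g})\le\int_\T\phi_{j,g}(\zeta,y)\,d\zeta\le\omega(C_{j,g})\qquad\text{for all }j,g,y.
\end{equation}

\noindent$\bullet$ Step 1: revealing one strip at a time. For $g\in\cG$ put
$$
\Pi_{j,g}:=\prod_{g'\in\cG,\ g'>g}\big(1-\tfrac12\phi_{j,g'}\big),\qquad Z_{j,g}:=\int\Pi_{j,g}\,d\sigma_j\,.
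$$
Call $(j,g)$ \emph{live} if $Z_{j,g}\ge P^{-1}$. Define $f_{j,g}:=Z_{j,g}^{-1}\int\phi_{j,g}\Pi_{j,g}\,d\sigma_j$ for live pairs, and $f_{j,g}:=c_0\,\omega(C_{j,g})$ for the others.

At a live pair, inserting the factor with index $g$ multiplies $Z_{j,g}$ by $1-\frac12f_{j,g}$. So the $j$th term of $\Psi$ is at least half the sum of the $f_{j,g}$ over live pairs. If some $(j,g)$ is not live, then this term is also at least $\log P\ge s/2\ge\omega(S_j)/2$. Therefore
\begin{equation}\label{psif}
\Psi\ge\frac14\sum_{g\in\cG}\sum_jf_{j,g}\,.
\end{equation}
Say that $g\in\cG$ \emph{fails} if $\sum_jf_{j,g}<c_0\,\omega(S'_g)-P^{-1/4}$. The multipliers $p^kq^i$ in the strips $S'_{g'}$ with $g'\ge g$ are all divisible by $\ell^{gs}$. Hence failure of $g$ is determined by $\ell^{gs}\zeta\bmod1$.

\medskip
\noindent$\bullet$ Step 2: the probability of one failure. We claim that
\begin{equation}\label{onefail}
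\Prob\big(g\text{ fails}\ \big|\ \ell^{(g+\Lambda)s}\zeta\bmod1\big)\le P^{-1/2}.
\end{equation}
The conditioning fixes the functions $y\mapsto\Pi_{j,g}$, and so fixes which pairs $(j,g)$ are live. Below, $j$ runs over those indices for which $(j,g)$ is live and $C_{j,g}$ is non-empty.

Let $k_j$ and $i_j$ be the least values of $k$ and of $i$ in $C_{j,g}$, and let $d_j:=p^{k_j}q^{i_j}$. Each value of $d_j$ arises from $O(1)$ indices $j$. We can write $f_{j,g}=\Phi_j(d_j\zeta)$, where
$$
\Phi_j(\xi):=\int\max_{(k,i)\in C_{j,g}}\chi_{I_{k,i}}\big(p^{k-k_j}q^{i-i_j}\xi+\lambda_{k,i}y\big)\,\frac{\Pi_{j,g}}{Z_{j,g}}\,d\sigma_j(y)
$$
is fixed by the conditioning. By \eqref{spread}, $0\le\Phi_j\le O(s^2)P^{-2}\le P^{-3/2}$. By \eqref{cellmean}, $\int\Phi_j$ lies between $c_0\,\omega(C_{j,g})$ and $\omega(C_{j,g})$. Also, $\Phi_j$ has Lipschitz constant $N^{O(1)}$. So for a constant $A$ independent of $\Lambda$, the Fej\'er mean of $\Phi_j$ of degree $N^A$ is within $N^{-2}$ of $\Phi_j$. This gives
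$$
\sum_jf_{j,g}=\sum_j\int\Phi_j+\Xi+O(N^{-1}),\qquad \Xi:=\sum_j\sum_{0<|t|\le N^A}c_{j,t}\,e^{2\pi\mathrm i\,td_j\zeta},
$$
where
$$
\sum_{j,t}|c_{j,t}|^2\le\sum_j\int\Phi_j^2\le P^{-3/2}\omega(S'_g)\le sP^{-3/2}.
$$

For a suitable integer constant $C_0$, the number $v_0:=\max\{0,(g-C_0)s\}$ satisfies $0\le v(d_j)-v_0\le(C_0+1)s$ for all $j$. We may assume that $(C_0+1)s\le A\log N$. Under the conditioning, $\ell^{v_0}\zeta$ is uniform on a coset of $\ell^{-W}\Z/\Z$, where $W:=(g+\Lambda)s-v_0\ge\Lambda s$. Group the terms of $\Xi$ by the residue of $td_j\ell^{-v_0}$ modulo $\ell^W$. By Lemma~\ref{cong}, if $\Lambda$ is large enough then each group has at most $P^{1/4}$ terms. By orthogonality on $\Z/\ell^W\Z$ and the Cauchy--Schwarz inequality, the conditional mean of $|\Xi|^2$ is at most $sP^{-5/4}$. Failure requires $|\Xi|>\frac12P^{-1/4}$, and \eqref{onefail} follows.

\medskip
\noindent$\bullet$ Step 3: conclusion. Let $B:=\gamma L/(2\Lambda s)$. Apply \eqref{onefail} to the elements of $\cG$ in decreasing order. The probability of at least $B$ failures is at most
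$$
2^{O(L/s)}P^{-B/2}\le e^{-\gamma L/(8\Lambda)}.
$$
If there are fewer failures, then \eqref{psif} gives
$$
4\Psi\ge c_0\Big(\frac{\gamma KL}\Lambda-BKs\Big)-O(LP^{-1/4})\ge\frac{c_0\gamma KL}{4\Lambda}\,,
$$
where we used $K\ge(\log N)^{-2}$. The lemma follows with $c_1:=c_0/(16\Lambda)$.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

Put $\tau:=c_1\gamma/4$ and choose $\eta>0$ with $\eta(2+\theta)\log p<\gamma\tau/8$. Choose $0<\ve<\frac12\min\{1,a\}$ so that $(1+\theta)\ve\le\theta/2$ and Lemma~\ref{full} applies with this $\eta$ to
$$
m:=\lceil(2+\theta)L\rceil .
$$
Let $w:=\lceil4\log_pN\rceil$. For each non-empty strip $S_j$ define
$$
m_j:=M+js,\qquad \xi_j:=0.x_{m_j+1}\ldots x_{m_j+w},\qquad \lambda_{k,i}:=p^{k-m_j}q^{N+i}\quad\big((k,i)\in S_j\big).
$$
Then $m_j+w\le2M$ and $1\le\lambda_{k,i}<pP$. Moreover, for $(k,i)\in S_j$,
\begin{equation}\label{split}
p^kq^{N+i}x=p^kq^{N+i}x^{(m_j)}+\lambda_{k,i}\,\xi_j+O(N^{-3})\,.
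\end{equation}
So once $x^{(m_j)}$ is known, the short word $\xi_j$ essentially decides which targets in $S_j$ are hit.

\medskip
\noindent$\bullet$ Step 1: reference measures. Let $\nu_j$ be the law of $\xi_j$ given the preceding $D$ digits $x_{(m_j-D,m_j]}$. Let $\Gamma_j$ be the set of $w$-digit numbers $y$ whose first $u$ digits have $\nu_j$-probability at most $P^{-5}$. If $\nu_j(\Gamma_j)<\frac12$, replace $\Gamma_j$ by the empty set. Otherwise, let $\sigma_j$ be $\nu_j$ conditioned on $\Gamma_j$.

For an arc $I$ with $|I|\le N^{-\kappa}\le p^{-u}$, the set $\{y\in[0,1):\lambda_{k,i}y\in I\}$ meets $O(P)$ cylinders of length $u$. Hence $\sigma_j$ satisfies \eqref{spread}.

The functions $-\log\mu(x_1\mid x_{(-t,0]})$ converge in $L^1$ as $t\to\infty$ to a function with mean $h$. By the chain rule and the mean ergodic theorem, it follows that
$$
-\frac1u\log\mu\big(x_{(m_j,m_j+u]}\mid x_{(m_j-D,m_j]}\big)\to h\qquad\text{in }L^1\text{ as }N\to\infty.
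$$
By stationarity this is uniform in $j$. As $P^{-5}\ge e^{-hu/2}$, the mean of $\nu_j(\Gamma_j)$ tends to $1$ before the replacement, and therefore also after it. That is,
\begin{equation}\label{typical}
\Prob(j\notin\cJ)=o(1)\quad\text{uniformly in $j$, where }\cJ:=\{j:\xi_j\in\Gamma_j\}.
\end{equation}
Since $M-D>bN$, the measures $\sigma_j$ and the set $\cJ$ are functions of $\cY$.

For a set of rows $\cK'$, define
$$
F_j^{\cK'}(y):=\prod_g\Big(1-\frac12\max_{(k,i)\in C_{j,g},\ k\in\cK'}\chi_{I_{k,i}}\big(p^kq^{N+i}x^{(m_j)}+\lambda_{k,i}y\big)\Big)
$$
and
$$
\Psi_{\cK'}:=-\sum_{j\in\cJ}\log\int F_j^{\cK'}\,d\sigma_j\ \ge0\,.
$$
We will bound $\E\Psi_{\cK^*}$ from below and from above.

\medskip
\noindent$\bullet$ Step 2: the lower bound. Condition on $\cY$. This fixes the array and $\fF$. It also fixes the differences
$$
p^kq^iz-p^kq^{N+i}x^{(m_j)}\equiv p^kq^{N+i}\big(x^{(2M)}-x^{(m_j)}\big)\pmod1\,.
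$$
Translate the arcs by these amounts, and restrict the array to the rows in $\cK'$ and the strips $S_j$ with $j\in\cJ$. Then $\Psi_{\cK'}$ is the value at $\zeta=z$ of the corresponding function $\Psi$ of Lemma~\ref{ldp}. Call $\cK'$ \emph{admissible} if it lies in $\fF$ and this restricted array is $(K,\gamma/2)$-balanced.

Let $\cZ$ be the union of those intervals $[np^{-m},(n+1)p^{-m})$ on which, for some admissible $\cK'$, the function $\Psi$ takes a value less than $c_1\gamma KL/4$. Each $\Psi$ has Lipschitz constant at most $4N^4p^{(1+\theta)L}$, so it varies by at most $1$ on such an interval. By Lemma~\ref{ldp},
$$
|\cZ|\le e^{\tau L}e^{-c_1\gamma L/2}=e^{-\tau L}.
$$
The set $\cZ$ is a function of $\cY$. Lemma~\ref{full} and \eqref{fano} therefore give
$$
\Prob(z\in\cZ)\le\frac{\eta m\log p+\log2}{\tau L}\le\frac\gamma4\,.
$$
By \eqref{typical}, with probability $1-o(1)$ at most $\gamma L/(2s)$ of the non-empty strips $S_j$ have $j\notin\cJ$. In a $(K,\gamma)$-balanced array these strips carry weight at most $\gamma KL/2$. So with probability at least $\gamma/2$, the set $\cK^*$ is admissible and $z\notin\cZ$. Thus
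\begin{equation}\label{lower}
\E\Psi_{\cK^*}\ge\tfrac18c_1\gamma^2KL\,.
\end{equation}

\noindent$\bullet$ Step 3: counting first hits. Say that the row $k$ is \emph{flagged at $j$} if
$$
\chi_{I_{k,i}}\big(p^kq^{N+i}x^{(m_j)}+\lambda_{k,i}\xi_j\big)>0\qquad\text{for some $i$ with }(k,i)\in S_j\,.
$$
This depends only on $x_{[1,m_j+w]}$. By \eqref{split}, a flagged row is not in $\cK^*$. Let $\cK_j$ be $\cK$ with all rows removed that are flagged at some $j'$ with $m_{j'}+w\le m_j$, and put $F_j:=F_j^{\cK_j}$. Then $\cK_j\supset\cK^*$, and the function $F_j$ is determined by
$$
\cP_j:=(x_{[1,m_j]},\cK)\,.
$$
A given row can belong to $\cK_j$ and be flagged at $j$ for at most $w/s+1=O(1)$ values of $j$. For each $j$ it meets $O(1)$ of the cells $C_{j,g}$. Hence
\begin{equation}\label{hits}
-\sum_j\log F_j(\xi_j)\ll\#(\cK\setminus\cK^*)\,.
\end{equation}

\noindent$\bullet$ Step 4: the upper bound. Let $G_j:=F_j/\int F_j\,d\sigma_j$ on $\Gamma_j$, and $G_j:=1$ elsewhere. Then $\int G_j\,d\nu_j=1$. Apply \eqref{gibbs} to the law of $\xi_j$ given $\cP_j$, with $\nu_j$ as the second measure, and take expectations. This yields
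\begin{align*}
\E\log G_j(\xi_j)&\le H(\xi_j\mid x_{(m_j-D,m_j]})-H(\xi_j\mid\cP_j)\\
&=\sum_{t=0}^{w-1}(h_{D+t}-h_{m_j+t})+H(\cK\mid x_{[1,m_j]})-H(\cK\mid x_{[1,m_j+w]})\,.
\end{align*}
The sum over $t$ is at most $w\delta_N$. The indices $j$ split into $O(1)$ classes in each of which the windows $(m_j,m_j+w]$ are disjoint. Within a class, the last two terms sum to at most $H(\cK\mid x_{[1,aN]})$. Therefore
\begin{equation}\label{upper}
\sum_j\E\log G_j(\xi_j)\le C\big(L\delta_N+H(\cK\mid x_{[1,aN]})\big)
\end{equation}
for a constant $C$. Finally, $F_j\le F_j^{\cK^*}$, and so
$$
\Psi_{\cK^*}\le-\sum_{j\in\cJ}\log\int F_j\,d\sigma_j=\sum_j\log G_j(\xi_j)-\sum_{j\in\cJ}\log F_j(\xi_j)\,.
$$
Combining this with \eqref{lower}, \eqref{hits} and \eqref{upper} gives \eqref{keyineq}. \qed

\subsection{Proof of Theorem~\ref{main}}

The `only if' part was dealt with after the statement. Suppose that the sum diverges, and let $y_n(x)$ depend on the first $\sqrt n$ digits of $x$. We are free to decrease $\psi$ as long as the sum still diverges. If $\psi$ is non-increasing then $\sum\min\{\psi(n),1/n\}=\infty$. So in either case we may assume that, for some $\kappa\in(0,1]$ and all $n$,
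$$
\psi(n)=0\qquad\text{or}\qquad4n^{-2}\le\psi(n)\le n^{-\kappa}.
$$
Suppose the conclusion is false. After setting finitely many values of $\psi$ to zero, the set
$$
G:=\{x:\|q^nx-y_n(x)\|\ge\psi(n)\text{ for all }n\}
$$
has positive measure, say $4\gamma$. Let $\ve,\tau,c$ be given by Proposition~\ref{key} for this $\gamma$.

Tile the large integers by consecutive blocks $[N,N+\lfloor\ve N\rfloor)$, and let $K_N$ be the sum of $\psi$ over a block. The left endpoints grow geometrically. Hence the blocks with $K_N<(\log N)^{-2}$ contribute a finite amount, and we discard them. By setting more values of $\psi$ to zero we arrange that $K_N\le1$. Splitting the blocks into finitely many classes and keeping one, we obtain a set $\cN$ of left endpoints such that
\begin{equation}\label{div}
\sum_{N\in\cN}K_N=\infty
\end{equation}
and $2\theta N\le\min\{aN'/2,\,D(N')\}$ whenever $N<N'$ lie in $\cN$. The last condition gives
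\begin{equation}\label{tele}
\sum_{N\in\cN}\delta_N\le\log p\,.
\end{equation}

For $N\in\cN$, let $A_N$ be the set of $x$ such that $\|q^nx^{(2M)}-y_n(x)\|<\frac34\psi(n)$ for some $n\in[N,N+L)$. Put
$$
G_N:=\T\setminus\bigcup_{N'\in\cN,\ N'<N}A_{N'}\,,\qquad\beta_N:=\mu(G_N\cap A_N)\,.
$$
The sets $G_N\cap A_N$ are disjoint, so $\sum\beta_N\le1$. For $n<N+L$, the error $q^n(x-x^{(2M)})$ is exponentially small in $N$. We may assume that all $N\in\cN$ are large, and then $G\subset G_N$. Note that $G_N$ depends only on the first $aN/2$ digits.

Let $I_{k,i}$ be the arc with centre $y_{N+i}(T^kx)$ and length $\psi(N+i)$, and let
$$
\cK:=\{0\le k<L:T^kx\in G_N\}.
$$
Both are functions of $x_{[1,aN]}$. Since $\E\,\#\cK\ge4\gamma L$, we have $\#\cK\ge2\gamma L$ with probability at least $2\gamma$. If $k\in\cK\setminus\cK^*$ then $T^kx\in G_N\cap A_N$. Hence
$$
\E\,\#(\cK\setminus\cK^*)\le\beta_NL\,.
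$$
Let $\fF$ consist of the sets obtained by deleting at most $\sqrt{\beta_N}\,L$ rows from $\cK$. As $\beta_N\to0$, for large $N$ we have $\#\fF\le e^{\tau L}$. Moreover, with probability at least $\gamma$ we have both $\cK^*\in\fF$ and $\#\cK^*\ge\gamma L$.

Each row has weight $K_N$. For each $i$, a strip of either kind contains at most $s$ pairs $(k,i)$, so every strip has weight at most $K_Ns$. Thus Proposition~\ref{key} applies with $K=K_N$, and gives
$$
\beta_N+\delta_N\ge c\,K_N\qquad\text{for all large }N\in\cN.
$$
In view of \eqref{tele} and $\sum\beta_N\le1$, this contradicts \eqref{div}. \qed

\subsection{Proof of Theorem~\ref{cover}}

\noindent$\bullet$ Step 1: a single target. We claim that for every $\gamma\in(0,1)$ there is $A$ such that, for all large $N$ and every function $y(x)$ of the first $aN/2$ digits of $x$, the set
$$
B:=\{x:\|q^nx-y(x)\|\ge A/N\text{ for all }N\le n<3N/2\}
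$$
satisfies $\mu(B)<\gamma$.

Put $\kappa:=\frac12$, $C_2:=2+2/\theta$ and $\gamma':=\gamma/(2C_2)$. Let $\ve,\tau,c$ be given by Proposition~\ref{key} for $\gamma'$. Choose an integer $\Delta$ with $1/\Delta<\min\{\tau,c/2\}$, and let $A:=\Delta/\ve$. Suppose that $\mu(B)\ge\gamma$.

Let $I_{k,i}$ have centre $y(T^kx)$ and length $\Delta/(C_2L)$. Split the rows $k$ with $T^kx\in B$ into residue classes modulo $\Delta$, and let $\cK$ be a largest class. Then $\cK^*=\cK$. With probability at least $\gamma/2$ we have $\#\cK\ge\gamma L/(2\Delta)$, in which case the rows of $\cK$ have total weight at least $\gamma'L$.

Restrict the array to $\cK$. A strip $S_j$ meets each row in at most $s/\theta+1$ points, and $\#\cK\le L/\Delta+1$. So $\omega(S_j)\le s$ for large $N$. The same holds for $S'_g$ if $v(q)>0$, since $S_g'$ then meets each row in at most $s$ points. If $v(q)=0$, then $S_g'$ meets at most $s/\Delta+1$ rows of $\cK$, each of weight $\Delta/C_2$, and again $\omega(S'_g)\le s$.

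Let $\fF$ consist of all sets of rows which lie in a single residue class modulo $\Delta$. Then $\#\fF\le\Delta2^{L/\Delta+1}\le e^{L/\Delta}$, and so $H(\cK)\le L/\Delta$. Proposition~\ref{key} with $K=1$ gives $1/\Delta+\delta_N\ge c$. This is impossible for large $N$, since $\delta_N\to0$. The claim follows.

\medskip
\noindent$\bullet$ Step 2: all targets. Fix an integer $R\ge4\theta/a$, and note that it does not depend on $\gamma$. Put $N_t:=R^t$. An \emph{interval of level $t$} is one of the form $[n/N_t,(n+1)/N_t)$. Such an interval, with centre $y$, is \emph{removed} if
$$
\big\|q^nx^{(2\lfloor\theta N_t\rfloor)}-y\big\|<(A+1)/N_t\qquad\text{for some }N_t\le n<3N_t/2\,.
$$
For large $t$, every point $y'$ of a removed interval satisfies $\|q^nx-y'\|<2(A+2)/n$ for some $n\ge N_t$. If the interval is not removed, then $\|q^nx-y\|\ge A/N_t$ for all $N_t\le n<3N_t/2$.

Fix a large $t_0$. All intervals of level $t_0$ \emph{survive}. An interval of level $t>t_0$ survives if it is not removed and lies in a survivor of level $t-1$. Let $Z_t$ be the number of survivors of level $t$.

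The survivors of level $t-1$ are determined by the first $aN_t/2$ digits of $x$. When there are any, choose one of their $RZ_{t-1}$ subintervals of level $t$ uniformly, using a random variable independent of $x$. Apply Step~1 to the centre of this subinterval, for each value of the auxiliary variable. We obtain
$$
\E\big[\mathbf 1_{\{Z_{t-1}>0\}}\,Z_t/Z_{t-1}\big]\le R\gamma\,.
$$
On the event that $Z_t\ge1$ for all $t$, the inequality between arithmetic and geometric means gives
$$
\frac1n\sum_{t=t_0+1}^{t_0+n}\frac{Z_t}{Z_{t-1}}\ge Z_{t_0}^{-1/n}\to1\qquad(n\to\infty).
$$
By Fatou's lemma, this event has probability at most $R\gamma$.

Consider the set of $x$ for which there is a $y$ with $\|q^nx-y\|\ge2(A+2)/n$ for all $n\ge N_{t_0}$. It is closed, it is contained in the above event, and it increases with $t_0$. Hence the supremum in Theorem~\ref{cover} is at most $2(A+2)$ outside a set of measure at most $R\gamma$. Letting $\gamma\to0$ completes the proof. \qed

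\section{Examples of applications}

We give two short applications. The first uses the fact that Theorems~\ref{main} and~\ref{cover} hold for \emph{every} ergodic measure of positive entropy. The second uses the freedom in the choice of targets.

\subsection{From measures to points: Furstenberg's theorem with a rate}

Furstenberg \cite{Furstenberg} proved that $\{p^kq^nx:k,n\ge0\}$ is dense in $\T$ for every irrational $x$. Bourgain, Lindenstrauss, Michel $\&$ Venkatesh \cite{BLMV} made this effective for Diophantine $x$, with a triple logarithmic rate in terms of $p^kq^n$. If the error is measured in terms of $n$ and a set of dimension zero is excluded, then any decreasing rate with divergent sum is attained.

\begin{corollary}
{\rm(i)} Let $y\in\T$ and let $\psi$ be non-increasing with $\sum\psi(n)=\infty$. Then every $x$ outside a set of Hausdorff dimension zero satisfies
$$
\inf_{k\ge0}\|p^kq^nx-y\|<\psi(n)\qquad\text{for infinitely many }n.
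$$
{\rm(ii)} If $n\psi(n)\to\infty$, then the exceptional set can be chosen independently of $y$.
\end{corollary}

\begin{proof}
In (i), the exceptional set is the union over $n_0$ of the closed sets
$$
X:=\{x:\|p^kq^nx-y\|\ge\psi(n)\text{ for all }k\ge0,\ n\ge n_0\},
$$
and $TX\subset X$. By Theorem~\ref{main}, $X$ carries no ergodic measure of positive entropy. By the variational principle it has zero topological entropy, and so it has dimension zero \cite{Furstenberg}. For (ii), take the union of the sets $X$ over all $y\in\T$. This union is closed by compactness and is again mapped into itself by $T$. Now argue in the same way using Theorem~\ref{cover}.
\end{proof}

\subsection{Moving targets: digits and recurrence}

Theorem~H says that $\mu$-almost every $x$ is normal to base $q$. Theorem~\ref{main} lets us prescribe words of logarithmic length at given positions. It also lets us take the starting point itself as the target.

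\begin{corollary}
{\rm(i)} Let $w_n$ be words in the alphabet $\{0,\dots,q-1\}$ whose lengths $r_n$ are non-decreasing and satisfy $\sum q^{-r_n}=\infty$. Then for $\mu$-almost all $x$ there are infinitely many $n$ such that the $n$th digit of $x$ in base $q$ is followed by $w_n$.

{\rm(ii)} Let $\psi$ be non-increasing with $\sum\psi(n)=\infty$. Then for $\mu$-almost all $x$ there are infinitely many $n$ with $\|(q^n-1)x\|<\psi(n)$.
\end{corollary}

\begin{proof}
For (i), let $y_n$ be the centre of the base $q$ cylinder defined by $w_n$, and take $\psi(n):=\frac12q^{-r_n}$. For (ii), replace $\psi(n)$ by $\min\{\psi(n),1/n\}$, and then by $0$ whenever it is less than $n^{-2}$. Apply the `moreover' part of Theorem~\ref{main} to $\psi/2$ with $y_n(x):=x^{(\lfloor\sqrt n\rfloor)}$.
\end{proof}

For example, the base $q$ expansion of $\mu$-almost every $x$ has, for infinitely many $n$, a run of at least $\log_q(n\log n)$ zeros after its $n$th digit.

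\end{document}
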